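\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\alp{\alpha}
\def\bet{\beta}
\def\gam{\gamma}
\def\lam{\lambda}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{\,{\rm d}}
\def\bN{\mathbb N}
\def\bQ{\mathbb Q}
\def\bR{\mathbb R}
\def\bT{\mathbb T}
\def\bZ{\mathbb Z}
\def\bx{\mathbf x}
\def\bz{\mathbf z}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\ft{\mathfrak t}
\def\fJ{\mathfrak J}
\def\fK{\mathfrak K}
\def\fM{\mathfrak M}
\def\fN{\mathfrak N}
\def\fU{\mathfrak U}
\def\cA{\mathcal A}
\def\cN{\mathcal N}
\def\sinc{\operatorname{sinc}}
\def\meas{\operatorname{meas}}

\begin{document}
\title{Sums of eight cubes with shifts}
\author{Claude}
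\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D75, 11L15, 11P05}
\keywords{Diophantine inequalities, Waring's problem, cubic Weyl sums}

\begin{abstract}
Fix $\eta>0$ and real numbers $\mu_1,\ldots,\mu_s$, the first of which is irrational. We prove that if $s\ge 8$ then every large real number lies within $\eta$ of a sum $(x_1-\mu_1)^3+\ldots+(x_s-\mu_s)^3$ with integers $x_i>\mu_i$, and that the number of such approximations obeys the expected asymptotic formula. Chow obtained these conclusions with nine and eleven variables respectively. Four variables suffice for almost all real numbers, and this is best possible. We also treat sums of eight arbitrary real cubic polynomials. The main ingredient is a sharp bound for the $u$th moment of the Weyl sum attached to a real cubic polynomial, valid for $u>8-4/49$.
\end{abstract}
\maketitle

\section{Introduction}
\label{intro}

Waring's problem with shifts, introduced by Chow \cite{Cho2015}, asks how many shifted powers are needed to approximate every large real number. This paper concerns the cubic case. Fix $\eta>0$, fix real numbers $\mu_1,\ldots,\mu_s$ such that $\mu_1\notin\bQ$, and put
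\[ F(\bx)=(x_1-\mu_1)^3+\ldots+(x_s-\mu_s)^3. \]
For $\tau\ge0$, let $N(\tau)$ count the solutions to
\begin{equation}\label{main}
|F(\bx)-\tau|<\eta
\end{equation}
in integers $x_1>\mu_1,\ldots,x_s>\mu_s$. Chow proved that $N(\tau)>0$ for all large $\tau$ when $s\ge9$, and found the asymptotic behaviour of $N(\tau)$ when $s\ge11$; see \cite[Theorems 1.1 and 1.5]{Cho2015}. He proposed $s=8$ as the next goal for the first of these results. We reach it for both.

\begin{thm}\label{Waring}
If $s\ge8$ then, as $\tau\to\infty$,
\[ N(\tau)\sim 2\eta\,\Gamma(4/3)^s\Gamma(s/3)^{-1}\tau^{s/3-1}. \]
In particular, for every sufficiently large real $\tau$ the inequality \eqref{main} is soluble in integers $x_i>\mu_i$.
\end{thm}

With half as many variables, the same formula holds in mean square. Write $Z(X)$ for the set of $\tau\in[0,X]$ with $N(\tau)=0$.

\begin{thm}\label{FullDensity}
If $s\ge4$ then, as $X\to\infty$,
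\begin{equation}\label{variance}
\int_0^X\bigl|N(\tau)-2\eta\,\Gamma(4/3)^s\Gamma(s/3)^{-1}\tau^{s/3-1}\bigr|^2\d\tau=o(X^{2s/3-1}),
\end{equation}
and $\meas(Z(X))=o(X)$. If $s=7$ then $\meas(Z(X))\ll X^{1/2}$.
\end{thm}

The estimate $\meas(Z(X))=o(X)$ was known for $s\ge5$, and it is false when $s=3$ and $\eta<1/4$; see \cite[Theorems 1.3 and 1.4]{Cho2015}. Thus four is exactly the number of shifted cubes needed to approximate almost all positive real numbers.

Our arguments apply to any real cubic polynomials, under the following hypothesis of Freeman \cite{Fre2003}.

\begin{defn}
Cubic polynomials $h_1,\ldots,h_s\in\bR[x]$ satisfy the \emph{irrationality condition} if, among all the coefficients of their non-constant terms, there are two whose ratio is irrational.
\end{defn}

\begin{thm}\label{general}
Suppose that $s\ge8$, and that the real cubic polynomials $h_1,\ldots,h_s$ satisfy the irrationality condition. Then, for every $\tau\in\bR$, the inequality
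\begin{equation}\label{genineq}
|h_1(x_1)+\ldots+h_s(x_s)-\tau|<\eta
\end{equation}
has infinitely many solutions $\bx\in\bZ^s$. If the leading coefficients $a_1,\ldots,a_s$ are positive then, as $\tau\to\infty$, the number of solutions $\bx\in\bN^s$ is asymptotic to
\[ 2\eta\,(a_1\cdots a_s)^{-1/3}\,\Gamma(4/3)^s\Gamma(s/3)^{-1}\tau^{s/3-1}. \]
\end{thm}

Solubility was previously known for $s\ge9$, by \cite[Theorem 1.7]{Cho2015}. The three theorems rest on one mean value estimate. For a large integer $P$, put
\[ g(\alp;h)=\sum_{x\le P}e(\alp h(x)). \]

\begin{thm}\label{Hua}
Fix a cubic polynomial $h\in\bR[x]$ and a real number $u>8-4/49$. Then, uniformly for intervals $\fU$ of length one,
\[ \int_\fU|g(\alp;h)|^u\d\alp\ll P^{u-3}. \]
\end{thm}

Let us compare these results with earlier work. The later papers \cite{Cho2016,Big2018} on shifted powers treat exponents $k\ge4$, and we know of no previous improvement for cubes. In Waring's problem itself, eight is the number of cubes in Vaughan's asymptotic formula \cite{Vau1986}, and Davenport \cite{Dav1939} showed that almost all positive integers are sums of four positive cubes. Both proofs use divisibility properties of cubes that are lost after a real shift. Even the analogue of Hua's fourth moment bound was not available in \cite{Cho2015}, where diminishing ranges serve as a substitute.

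One expects \eqref{main} to be soluble for all large $\tau$ as soon as $s\ge4$. We do not prove this, nor do we match Linnik's seven cubes theorem \cite{Lin1943}. To reach $s=7$ by our method one would have to improve upon the fourth moment bound for all values of $|g|$ above $P^{2/3}$, and we do so only above $P^{83/112}$.

There are two steps in the proof of Theorem \ref{Hua}. The first is to recover Hua's fourth moment bound. Van der Corput's $B$-process turns the shift into a linear twist, which can be discarded by counting solutions, and then a theorem of Robert and Sargos \cite{RS2006} applies. This interplay between counting and the $B$-process comes from their paper. With Weyl's inequality it gives Theorem \ref{Hua} for $u>8$.

The second step is to show that values of size about $P^{3/4}$ are rarer than the fourth moment suggests. We difference so that each difference has the form $2km$, with $k$ small. This bounds $|g(\alp;h)|^2$ by an average of quantities $S_m(m\alp)$, where each $S_m$ has period one and is independent of the lower coefficients of $h$. A cubic phase in $k$ survives the differencing, and the restriction estimate of Hughes and Wooley \cite{HW2022} shows that the large values of the $S_m$ carry little of their mean square. Finally, the dilates by $m$ of arbitrary periodic functions are almost orthogonal.

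Several of these devices have precedents. Vaughan \cite{Vau1989} exploited the cubic phase left by differencing, on average over a factor of the difference. Ding, Li, Liu, Sun and Zhao \cite{DLLSZ} use Cauchy's inequality to create such a factor in their work on eight cubes of primes. Dilates of sets of large values are central to the work of Chow and Dietmann \cite{CD2026}, and our use of translations is in the spirit of Wooley \cite{Woo2012}. To pass from Theorem \ref{Hua} to inequalities we follow \cite{Cho2015} in using Freeman's form \cite{Fre2002,Fre2003} of the Davenport--Heilbronn method \cite{DH1946}. The mean square argument goes back to Parsell and Wooley \cite{PW2014}.

In \S\ref{prelim} we prove the fourth moment bound and state the results that we quote. The large values estimate occupies \S\ref{LV}, and Theorem \ref{Hua} is deduced in \S\ref{MV}. Theorems \ref{Waring}, \ref{FullDensity} and \ref{general} are then proved in \S\S\ref{AF}, \ref{FD} and \ref{gen}.

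Any estimate containing $\eps$ is asserted for each $\eps>0$. Implied constants may depend on $\eps$, $s$, $u$, $\eta$ and the polynomials under consideration. A sum over $x\le P$ runs over positive integers. We write $e(z)=e^{2\pi iz}$, $\bT=\bR/\bZ$ and $\sinc(z)=z^{-1}\sin z$, and $\|\alp\|$ is the distance from $\alp$ to $\bZ$.

\section{Preliminary estimates}
\label{prelim}

We begin with the usual link between fourth moments and counting. Let $(\lam_n)$ be a finite real sequence, let $|c_n|\le1$, and let $I$ be an interval of length $T$. If $\cN$ is the number of quadruples with $|\lam_{n_1}+\lam_{n_2}-\lam_{n_3}-\lam_{n_4}|\le T^{-1}$, then
\begin{equation}\label{count}
\int_I\Bigl|\sum_n c_ne(\lam_nt)\Bigr|^4\d t\ll T\cN\ll\int_0^T\Bigl|\sum_n e(\lam_nt)\Bigr|^4\d t.
\end{equation}
For the first inequality, insert the weight $\sinc^2(\pi(t-t_0)/T)$, where $t_0$ is the midpoint of $I$, and expand. For the second, use the weight $\max(0,1-2|t|/T)$, whose Fourier transform is nonnegative.

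\begin{lemma}[{Robert and Sargos \cite[Theorem 2]{RS2006}}]\label{RS}
For $Y\ge1$ and $\delta>0$, the inequality
\[ |n_1^{3/2}+n_2^{3/2}-n_3^{3/2}-n_4^{3/2}|\le\delta Y^{3/2} \]
has $O(Y^{2+\eps}+\delta Y^{4+\eps})$ solutions in integers $n_i\in(Y,2Y]$.
\end{lemma}

\begin{lemma}\label{fourth}
Fix a cubic polynomial $h\in\bR[x]$. Then, uniformly for unit intervals $\fU$,
\[ \int_\fU|g(\alp;h)|^4\d\alp\ll P^{2+\eps}. \]
\end{lemma}

\begin{proof}
For large $X$, let $\cN(X)$ count the integral solutions to
\[ |h(x_1)+h(x_2)-h(x_3)-h(x_4)|\le1,\qquad X<x_i\le2X. \]
By a dyadic dissection and \eqref{count}, it is enough to prove that $\cN(X)\ll X^{2+\eps}$. Write $h(x)=a(x-\mu)^3+bx+c$. Each solution satisfies
\[ (x_1-\mu)^3+(x_2-\mu)^3-(x_3-\mu)^3-(x_4-\mu)^3\ll X, \]
so \eqref{count} gives
\[ \cN(X)\ll X\int_0^{1/X}|f(\alp)|^4\d\alp,\qquad\text{where}\quad f(\alp)=\sum_{X<x\le2X}e(\alp(x-\mu)^3). \]
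The range $\alp\le2X^{-3}$ contributes $O(X)$ to the integral. It therefore suffices to show that
\begin{equation}\label{dyadic}
\int_A^{2A}|f(\alp)|^4\d\alp\ll X^{1+\eps}\qquad(X^{-3}\le A\le X^{-1}).
\end{equation}

Put $Y=AX^2$, so that $Y\le X$. For $A\le\alp\le2A$ and $X\le x\le2X$, the derivative $3\alp(x-\mu)^2$ of the phase lies in $[2Y,25Y]$. If $Y\le1/50$ then $f(\alp)\ll Y^{-1}$ by the Kusmin--Landau inequality \cite[Theorem 2.1]{GK1991}. The integral in \eqref{dyadic} is then $O(A^{-3}X^{-8})=O(X)$.

Now let $Y>1/50$. The derivative takes the value $n$ at $x=\mu+(n/3\alp)^{1/2}$, and the second derivative there is $(12\alp n)^{1/2}$. The $B$-process \cite[Lemma 3.6]{GK1991} thus gives
\[ f(\alp)=e(1/8)\sum_{n\in I(\alp)}\frac{e(-\mu n-tn^{3/2})}{(12\alp n)^{1/4}}+O\bigl((AX)^{-1/2}+\log X\bigr), \]
where $t=2(27\alp)^{-1/2}$ and $I(\alp)$ is a subinterval of $[2Y,25Y]$. The error term is $O(X^{1/2})$, so it contributes $O(X)$ to \eqref{dyadic}. We remove the dependence of the range on $\alp$ by the inequality
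\[ \Bigl|\sum_{n\in I(\alp)}z_n\Bigr|\ll\int_0^1\min(X,\|\theta\|^{-1})\Bigl|\sum_{2Y\le n\le25Y}z_ne(n\theta)\Bigr|\d\theta. \]
Note that $0<t<A^{-1/2}$ and $|{\rm d}\alp/{\rm d}t|\ll A^{3/2}$. By H\"older's inequality, the contribution of the main term to \eqref{dyadic} is
\[ \ll X^\eps(AY)^{-1}A^{3/2}\sup_{|c_n|\le1}\int_0^{A^{-1/2}}\Bigl|\sum_{2Y\le n\le25Y}c_ne(tn^{3/2})\Bigr|^4\d t. \]
Split the sum into $O(1)$ dyadic ranges, and apply \eqref{count} and Lemma \ref{RS}. Since $A^{1/2}Y^{-3/2}=(XY)^{-1}\le Y^{-2}$, the last integral is $O(A^{-1/2}Y^{2+\eps})$. The whole expression is therefore $O(X^\eps Y)$, which proves \eqref{dyadic}.
\end{proof}

The next estimate is classical.

\begin{lemma}\label{recip}
Let $X,Y\ge1$. Suppose that $q\in\bN$ and $a\in\bZ$ are coprime, with $|q\bet-a|\le q^{-1}$. Then, both for $Q=q$ and for $Q=q+XY|q\bet-a|$,
\[ \sum_{n\le X}\min(Y,\|n\bet\|^{-1})\ll(XY/Q+X+Q)\log(2XYq). \]
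\end{lemma}

\begin{proof}
The case $Q=q$ follows from \cite[Lemma 2.2]{Vau1997}. In the other case put $\delta=|q\bet-a|$; we may suppose that $XY\delta>q$. Dirichlet's theorem gives a reduced fraction $a'/q'$ with $q'\le2/\delta$ and $|q'\bet-a'|\le\delta/2$. This differs from $a/q$, so $1\le|aq'-a'q|\le q'\delta+1/2$. Hence $q'\asymp\delta^{-1}\asymp XY/Q$, and we apply the first case to $a'/q'$.
\end{proof}

We quote three further results. The first is a discrete restriction estimate.

\begin{lemma}[{Hughes and Wooley \cite[Theorem 1.2]{HW2022}}]\label{HW}
For any complex numbers $b_1,\ldots,b_K$,
\[ \int_{\bT^2}\Bigl|\sum_{k\le K}b_ke(\gam k^3+\zeta k)\Bigr|^{10}\d\gam\d\zeta\ll K^{1+\eps}\Bigl(\sum_{k\le K}|b_k|^2\Bigr)^5. \]
\end{lemma}

The second handles values above the Weyl bound.

\begin{lemma}[{Chow \cite[Lemma 2.4]{Cho2015}}]\label{ChowMajor}
Fix a cubic polynomial $h\in\bR[x]$, and fix $u>6$ and $\kappa>0$. Let $\fN$ be the set of $\alp\in\bR$ with $|g(\alp;h)|>P^{3/4+\kappa}$. Then, uniformly for unit intervals $\fU$,
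\[ \int_{\fU\cap\fN}|g(\alp;h)|^u\d\alp\ll P^{u-3}. \]
\end{lemma}

The third is the only place where irrationality enters. It is due to Freeman \cite[Lemmas 8 and 9]{Fre2003}, and is the case $\xi=1/4$ of \cite[Lemma 2.5]{Cho2015}.

\begin{lemma}\label{Freeman}
If the real cubic polynomials $h_1,h_2$ satisfy the irrationality condition, then there is a function $T(P)$, tending to infinity with $P$, for which
\[ \sup_{P^{-11/4}\le|\alp|\le T(P)}|g(\alp;h_1)g(\alp;h_2)|=o(P^2). \]
\end{lemma}

\section{Large values of cubic Weyl sums}
\label{LV}

The estimate of this section is uniform in the lower coefficients. Put
\[ g^*(\alp)=\sup_{\alp_1,\alp_2\in\bR}\Bigl|\sum_{x\le P}e(\alp x^3+\alp_2x^2+\alp_1x)\Bigr|. \]

\begin{thm}\label{large}
If $P^{1/5}\le V\le P^{29/112}$ then
\[ \meas\{\alp\in\bT:g^*(\alp)\ge P/V\}\ll P^{\eps-127/49}V^{44/7}. \]
\end{thm}

At $V=P^{1/4}$ this bound is $P^{\eps-50/49}$, whereas the fourth moment gives only $P^{\eps-1}$ for a fixed polynomial. Throughout the section we write
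\[ K=\lfloor P^{1/7}\rfloor,\qquad M=\lfloor P^{6/7}\rfloor,\qquad L=P^{29/49}V^{-16/7}. \]
In the given range of $V$ we have
\begin{equation}\label{params}
1\le L\le K,\qquad KM\le P\ll KM,\qquad M\asymp K^6,\qquad L^7\asymp KP^4V^{-16},
\end{equation}
and the bound to be proved is $O(P^{\eps-2}V^4L^{-1})$.

For $1\le m\le M$ and $\bet\in\bT$, define
\begin{equation}\label{Sdef}
S_m(\bet)=\sup_{\xi,\zeta\in\bT}\Bigl|\sum_{k\le K}\ \sum_{km<y\le P-km}e(2\bet m^2k^3+6\bet ky^2+\xi ky+\zeta k)\Bigr|.
\end{equation}
The sum has at most $KP$ terms, and the coefficient of $\bet$ in each phase is $O(KP^2)$. Hence $S_m$ is Lipschitz continuous with constant $O(P^4)$.

\begin{lemma}\label{diff}
For every $\alp$,
\[ g^*(\alp)^2\le\frac{3P^2}M+\frac{6P}{KM}\sum_{m\le M}S_m(m\alp). \]
\end{lemma}

\begin{proof}
Let $\phi(x)=e(\alp x^3+\alp_2x^2+\alp_1x)$ for $1\le x\le P$, and let $\phi(x)=0$ for all other integers $x$. Put $C(d)=\sum_y\phi(y+d)\overline{\phi(y-d)}$. Then $C(0)=P$ and $C(-d)=\overline{C(d)}$, while for $d>0$ we have
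\[ C(d)=\sum_{d<y\le P-d}e(2\alp d^3+6\alp dy^2+4\alp_2dy+2\alp_1d). \]
In particular $|\sum_{k\le K}C(km)|\le S_m(m\alp)$ for $1\le m\le M$. For each $k\le K$,
\[ M\sum_x\phi(x)=\sum_x\sum_{j\le M}\phi(x+2kj), \]
and at most $P+2KM\le3P$ integers $x$ contribute on the right. By Cauchy's inequality,
\[ M^2\Bigl|\sum_x\phi(x)\Bigr|^2\le3P\sum_{|m|<M}(M-|m|)C(km). \]
The lemma follows on summing over $k$ and then applying the triangle inequality in $m$.
\end{proof}

We shall bound the sums over $y$ in terms of
\[ \Sigma(\bet)=KP+\sum_{n\le48KP}\min(P,\|n\bet\|^{-1}). \]
For any intervals $I_k\subseteq[-2P,2P]$ and real numbers $\theta_k$, Weyl differencing and the divisor bound give
\begin{equation}\label{quad}
\begin{split}
\sum_{k\le K}\Bigl|\sum_{z\in I_k}e(6\bet kz^2+\theta_kz)\Bigr|^2
&\ll KP+\sum_{k\le K}\sum_{d\le4P}\min(P,\|12kd\bet\|^{-1})\\
&\ll P^\eps\Sigma(\bet).
\end{split}
\end{equation}
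Let $\fK$ be the set of $\bet\in\bT$ such that $\|q\bet\|\le(KLP)^{-1}$ for some positive integer $q\le P/L$. On this set we need no cancellation in $k$.

\begin{lemma}\label{onK}
For each $m\le M$,
\[ \int_\fK S_m(\bet)^2\d\bet\ll KL^{-1}P^{1+\eps}. \]
\end{lemma}

\begin{proof}
Cauchy's inequality and \eqref{quad} give $S_m(\bet)^2\ll KP^\eps\Sigma(\bet)$. If $\bet\in\fK$ then there is a reduced fraction $a/q$ with $q\le P/L$ and $|q\bet-a|\le(KLP)^{-1}$. As $q+KP^2|q\bet-a|\ll P$, Lemma \ref{recip} yields
\[ \Sigma(\bet)\ll\frac{KP^{2+\eps}}{q(1+KP^2|\bet-a/q|)}. \]
The integral of the right hand side over the arc about $a/q$ is $O(P^\eps/q)$. Summing over $a$ modulo $q$ and over $q\le P/L$, we find that $\int_\fK\Sigma(\bet)\d\bet\ll P^{1+\eps}/L$.
\end{proof}

Away from $\fK$ we use three properties of $\bet$. The last of them will reduce the supremum over $\xi$ in \eqref{Sdef} to a maximum over a small set.

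\begin{lemma}\label{offK}
Let $\bet\in\bT\setminus\fK$.
\begin{enumerate}
\item[(i)] We have $\Sigma(\bet)\ll KLP^{1+\eps}$.
\item[(ii)] Each arc of length $K^{-3}$ in $\bT$ contains $\bet m^2$ for $O(P^\eps MK^{-3})$ values of $m\le M$.
\item[(iii)] There is a set $\Xi\subset\bT$ with $O(KL)$ elements such that, for every $\xi\in\bT$, one can find $\xi_0\in\Xi$ and an integer $t$ with
\[ |t|<P,\qquad\|\xi+12\bet t-\xi_0\|\le(KP)^{-1}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a reduced fraction $a/q$ with $q\le KLP$ and $|q\bet-a|\le(KLP)^{-1}$. Since $\bet\notin\fK$ we have $q>P/L$, and Lemma \ref{recip} gives (i).

By \eqref{params} we also have $M\le q\ll K^3M$. Weyl differencing, the divisor bound and Lemma \ref{recip} therefore give
\[ \sum_{c\le K^3}\Bigl|\sum_{m\le M}e(c\bet m^2)\Bigr|^2\ll K^3M+P^\eps\sum_{n\le2K^3M}\min(M,\|n\bet\|^{-1})\ll P^\eps K^3M. \]
On majorising the arc by a Fej\'er kernel, we see that the number of $m$ in (ii) is
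\[ \ll K^{-3}\Bigl(M+\sum_{c\le K^3}\Bigl|\sum_{m\le M}e(c\bet m^2)\Bigr|\Bigr)\ll MK^{-3}+P^\eps M^{1/2}. \]
As $M\asymp K^6$, this proves (ii).

For (iii) we use Ruzsa's covering argument. Let $\cA$ be the union of the $P$ arcs of length $(KP)^{-1}$ centred at the points $12\bet t$, for $1\le t\le P$. Suppose that some point lies in $r+1$ of these arcs, where $r\ge1$. Taking differences, we obtain $r$ distinct integer pairs $(t,b)$ with $1\le t\le P$ and $|12\bet t-b|\le(KP)^{-1}$. Any two of them satisfy $|bt'-b't|\le2/K<1$. They are thus positive multiples of a single primitive pair $(t_0,b_0)$, and one of the multipliers is at least $r$. Hence
\[ 12t_0\le12P/r,\qquad\|12t_0\bet\|\le(rKP)^{-1}. \]
Since $\bet\notin\fK$, this forces $r<12L$. It follows that $\meas(\cA)\ge(13KL)^{-1}$.

Now take a maximal set $\Xi$ for which the translates $\xi_0+\cA$, with $\xi_0\in\Xi$, are pairwise disjoint. Then $|\Xi|\le13KL$. By maximality, every translate $\xi+\cA$ meets some $\xi_0+\cA$, and this gives (iii).
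\end{proof}

Part (i) alone would give $S_m(\bet)^{10}\ll K^{10}L^5P^{5+\eps}$. The next lemma saves a factor $K^2/L$ on average over $m$.

\begin{lemma}\label{tenth}
If $\bet\in\bT\setminus\fK$ then
\[ \sum_{m\le M}S_m(\bet)^{10}\ll MK^8L^6P^{5+\eps}. \]
\end{lemma}

\begin{proof}
Let $\Xi$ be as in Lemma \ref{offK}. For an integer $j\ge0$, and for $\theta\in\bT$ and $\xi_0\in\Xi$, put
\[ E_{j,\theta,\xi_0}(\gam,\zeta)=\sum_{k\le K}b_ke(2\gam k^3+\zeta k), \]
where
\[ b_k=\Bigl(\frac kK\Bigr)^j\sum_{|z|\le2P}\Bigl(\frac z{2P}\Bigr)^je(6\bet kz^2+\xi_0kz+\theta z). \]
These trigonometric polynomials do not depend on $m$. Our first task is to bound $S_m(\bet)$ in terms of them.

Fix $m$, $\xi$ and $\zeta$ in \eqref{Sdef}. Choose $\xi_0$ and $t$ as in Lemma \ref{offK}(iii), so that $\xi+12\bet t\equiv\xi_0+\rho\pmod1$ with $|\rho|\le(KP)^{-1}$. Substitute $y=z+t$. Then $|z|\le2P$, and the phase becomes
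\[ 2\bet m^2k^3+6\bet kz^2+\xi_0kz+\rho kz+\zeta'k \]
modulo one, for some $\zeta'$ independent of $k$ and $z$. The range of summation consists of those $y$ for which both $y+km$ and $y-km$ lie in $[1,P]$. With $\Delta(\theta)=\sum_{x\le P}e(-x\theta)$, its indicator function is
\[ \int_{\bT^2}\Delta(\theta_1)\Delta(\theta_2)\,e\bigl((\theta_1+\theta_2)(z+t)+(\theta_1-\theta_2)mk\bigr)\d\theta_1\d\theta_2. \]
We also have
\[ e(\rho kz)=\sum_{j\ge0}\frac{(4\pi i\rho KP)^j}{j!}\Bigl(\frac kK\Bigr)^j\Bigl(\frac z{2P}\Bigr)^j. \]
Inserting these expansions gives
\begin{equation}\label{separate}
S_m(\bet)\le\sum_{j\ge0}\frac{(4\pi)^j}{j!}\int_{\bT^2}|\Delta(\theta_1)\Delta(\theta_2)|\max_{\xi_0\in\Xi}\,\sup_{\zeta}|E_{j,\theta_1+\theta_2,\xi_0}(\bet m^2,\zeta)|\d\theta_1\d\theta_2.
\end{equation}
The total mass of the weights in \eqref{separate} is $O(\log^2P)$, and $|\Xi|\ll KL$. By H\"older's inequality, it is now enough to prove that
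\begin{equation}\label{Egoal}
\sum_{m\le M}\sup_\zeta|E(\bet m^2,\zeta)|^{10}\ll MK^7L^5P^{5+\eps},
\end{equation}
uniformly for $E=E_{j,\theta,\xi_0}$.

On $[-2P,2P]$ the weight $(z/2P)^j$ is bounded by $1$ and has total variation at most $2$. Partial summation, \eqref{quad} and Lemma \ref{offK}(i) thus give $\sum_k|b_k|^2\ll KLP^{1+\eps}$. By Lemma \ref{HW} and periodicity,
\[ \int_{\bT^2}|E(\gam,\zeta)|^{10}\d\gam\d\zeta\ll K^6L^5P^{5+\eps}. \]
Divide $\bT^2$ into $K^4$ boxes $B$ with sides $K^{-3}$ in $\gam$ and $K^{-1}$ in $\zeta$. The polynomial $E$ is unchanged by convolution with a product of de la Vall\'ee Poussin kernels of orders $2K^3$ and $K$, and this product is
\[ \ll K^4(1+K^3\|\gam\|)^{-2}(1+K\|\zeta\|)^{-2}. \]
H\"older's inequality therefore yields
\[ \sum_B\sup_B|E|^{10}\ll K^4\int_{\bT^2}|E(\gam,\zeta)|^{10}\d\gam\d\zeta\ll K^{10}L^5P^{5+\eps}. \]
By Lemma \ref{offK}(ii), each box accounts for $O(P^\eps MK^{-3})$ terms in \eqref{Egoal}. This establishes \eqref{Egoal}.
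\end{proof}

Our last lemma says that dilates of periodic functions are almost orthogonal.

\begin{lemma}\label{dilates}
Let $\Phi_1,\ldots,\Phi_M:\bT\to\bR$ be Lipschitz continuous with constant $O(P^4)$. Then
\[ \int_\bT\Bigl|\sum_{m\le M}\bigl(\Phi_m(m\alp)-\widehat\Phi_m(0)\bigr)\Bigr|^2\d\alp\ll1+P^\eps\sum_{m\le M}\int_\bT\Phi_m(\bet)^2\d\bet. \]
\end{lemma}

\begin{proof}
Let $\nu(n)$ be the number of $m\le M$ dividing $n$. By Parseval's identity and Cauchy's inequality, the left hand side is
\[ \sum_{n\ne0}\Bigl|\sum_{m\le M,\ m\mid n}\widehat\Phi_m(n/m)\Bigr|^2\le\sum_{m\le M}\sum_{l\ne0}\nu(lm)|\widehat\Phi_m(l)|^2. \]
For $|l|\le P^5$ we have $\nu(lm)\ll P^\eps$. The other terms contribute $O(M^2P^{-2})=O(1)$, because $\nu(lm)\le M$ and $\sum_ll^2|\widehat\Phi_m(l)|^2\ll P^8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $W$ be the set of $\alp\in\bT$ with $g^*(\alp)\ge P/V$, and put
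\[ \Lambda=\frac{KP}{24V^2},\qquad\Phi_m=\max(S_m-\Lambda,0). \]
Since $M\ge6V^2$, Lemma \ref{diff} gives $\sum_mS_m(m\alp)\ge2M\Lambda$ on $W$. Hence
\begin{equation}\label{onW}
\sum_{m\le M}\Phi_m(m\alp)\ge M\Lambda\qquad(\alp\in W).
\end{equation}

We have $\Phi_m^2\le\min(S_m^2,\Lambda^{-8}S_m^{10})$. Apply Lemma \ref{onK} on $\fK$ and Lemma \ref{tenth} on its complement. By the last relation in \eqref{params}, this gives
\begin{equation}\label{meansq}
\frac1M\sum_{m\le M}\int_\bT\Phi_m(\bet)^2\d\bet\ll P^\eps\bigl(KPL^{-1}+V^{16}P^{-3}L^6\bigr)\ll KL^{-1}P^{1+\eps}.
\end{equation}
The right hand side is $o(\Lambda^2)$ for small $\eps$, because $V^4\le P^{29/28}$ and $KP\asymp P^{8/7}$. Cauchy's inequality now shows that $\sum_m\widehat\Phi_m(0)\le M\Lambda/2$. From \eqref{onW}, Lemma \ref{dilates} and \eqref{meansq}, we conclude that
\[ M^2\Lambda^2\meas(W)\ll MKL^{-1}P^{1+\eps}. \]
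As $KM\asymp P$, this says that $\meas(W)\ll P^{\eps-2}V^4L^{-1}$, as required.
\end{proof}

\section{An analogue of Hua's lemma}
\label{MV}

We can now prove Theorem \ref{Hua}. After rescaling $\alp$ we may suppose that $h$ is monic. Then $g(\alp)=g(\alp;h)$ satisfies $|g(\alp)|\le g^*(\alp)$. Let $\kappa\in(0,1/20)$ be small in terms of $u$. We divide $\fU$ into three parts according to the size of $g$.

The part where $|g(\alp)|>P^{3/4+\kappa}$ contributes $O(P^{u-3})$, by Lemma \ref{ChowMajor}.

By Lemma \ref{fourth}, the part where $|g(\alp)|\le P^{83/112}$ contributes
\[ \ll P^{83(u-4)/112+2+\eps}=P^{u-2-29(u-4)/112+\eps}. \]
This is $O(P^{u-3})$, since $u-4>192/49>112/29$.

The remaining part is covered by $O(\log P)$ sets on which $P/V<|g(\alp)|\le2P/V$, with $P^{1/4-\kappa}\le V\le P^{29/112}$. As $g^*$ has period one, Theorem \ref{large} shows that each of them contributes
\[ \ll P^{u-127/49+\eps}V^{44/7-u}\le P^{u-3+\eps}P^{20/49-(1/4-\kappa)(u-44/7)}. \]
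Our hypothesis on $u$ is equivalent to $(u-44/7)/4>20/49$. The final exponent is therefore negative once $\kappa$ is small, and Theorem \ref{Hua} follows.

\section{An asymptotic formula}
\label{AF}

Here we prove Theorem \ref{Waring}, in a setting general enough for the next two sections. Let $s\ge4$, and let $h_1,\ldots,h_s$ be real cubic polynomials that satisfy the irrationality condition, with leading coefficients $a_1,\ldots,a_s$. Some non-constant term has a coefficient outside $a_1\bQ$, so after relabelling we may suppose that the pair $h_1,h_2$ satisfies the condition. Let $R(\tau)$ count the integral solutions $\bx\in[1,P]^s$ to \eqref{genineq}, and define
\[ \fJ(t)=\int_\bR\Bigl(\prod_{i\le s}\int_0^1e(a_i\gam z^3)\d z\Bigr)e(-\gam t)\d\gam. \]
Each inner integral is $O((1+|\gam|)^{-1/3})$, so the outer one converges absolutely. By Fourier inversion, $\fJ$ is the density of $a_1z_1^3+\ldots+a_sz_s^3$ when $\bz$ is uniformly distributed in $[0,1]^s$. It is continuous, nonnegative and compactly supported. If all the $a_i$ are positive then Dirichlet's integral gives
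\begin{equation}\label{Jvalue}
\fJ(t)=(a_1\cdots a_s)^{-1/3}\,\Gamma(4/3)^s\Gamma(s/3)^{-1}t^{s/3-1}\qquad(0\le t\le\min_ia_i).
\end{equation}

Write
\[ g_i(\alp)=g(\alp;h_i),\qquad v_i(\alp)=\int_0^Pe(a_i\alp z^3)\d z, \]
and put $G=g_1\cdots g_s$ and $v=v_1\cdots v_s$. Fix $\delta\in(0,\eta)$. Let $w_+$ be the trapezoidal function that equals $1$ for $|t|\le\eta$ and vanishes for $|t|\ge\eta+\delta$. Let $w_-$ be the one that equals $1$ for $|t|\le\eta-\delta$ and vanishes for $|t|\ge\eta$. Their Fourier transforms satisfy
\begin{equation}\label{kernel}
\widehat w_\pm(\alp)=2\eta\pm\delta+O(|\alp|),\qquad\widehat w_\pm(\alp)\ll_\delta\min(1,\alp^{-2}).
\end{equation}
Finally, put
\[ D_\pm(\alp)=G(\alp)\widehat w_\pm(\alp)-(2\eta\pm\delta)v(\alp). \]
By Fourier inversion,
\[ \sum_{x_1,\ldots,x_s\le P}w_\pm\Bigl(\sum_{i\le s}h_i(x_i)-\tau\Bigr)=(2\eta\pm\delta)P^{s-3}\fJ(\tau/P^3)+\widehat D_\pm(\tau). \]
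The two sums on the left bound $R(\tau)$ from above and below, so
\begin{equation}\label{sandwich}
|R(\tau)-2\eta P^{s-3}\fJ(\tau/P^3)|\le\delta P^{s-3}\fJ(\tau/P^3)+|\widehat D_+(\tau)|+|\widehat D_-(\tau)|.
\end{equation}

\begin{lemma}\label{DH}
Let $j\in\{1,2\}$, and suppose that $js\ge8$. Then, for fixed $\delta$,
\[ \int_\bR|D_\pm(\alp)|^j\d\alp=o(P^{js-3}). \]
\end{lemma}

\begin{proof}
With $T(P)$ as in Lemma \ref{Freeman}, we use the major, minor and trivial arcs
\[ \fM=\{|\alp|\le P^{-11/4}\},\quad\fm=\{P^{-11/4}<|\alp|\le T(P)\},\quad\ft=\{|\alp|>T(P)\}. \]
If $1\le x\le P$ and $x-1\le z\le x$ then $h_i(x)-a_iz^3\ll P^2$. On $\fM$ we thus have $g_i(\alp)-v_i(\alp)\ll P^3|\alp|\le P^{1/4}$, and so $D_\pm(\alp)\ll P^{s-3/4}$ by \eqref{kernel}. Hence $\fM$ contributes $O(P^{js-7/2})$. The bound $v_i(\alp)\ll|\alp|^{-1/3}$ gives
\[ \int_{\fm\cup\ft}|v(\alp)|^j\d\alp\ll P^{11(js-3)/12}. \]

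It remains to integrate $|G\widehat w_\pm|^j$ over $\fm\cup\ft$. Since $js-1/20>8-4/49$, H\"older's inequality and Theorem \ref{Hua} show that
\begin{equation}\label{unit}
\int_\fU|G|^j\d\alp\ll P^{js-3},\qquad
\int_\fU|g_1g_2|^{j-1/40}|g_3\cdots g_s|^j\d\alp\ll P^{js-3-1/20},
\end{equation}
uniformly for unit intervals $\fU$. We sum over unit intervals using \eqref{kernel}. By the first bound in \eqref{unit}, the trivial arcs contribute $O(P^{js-3}/T(P))$. By the second, and Lemma \ref{Freeman}, the minor arcs contribute
\[ \ll P^{js-3-1/20}\sup_{\alp\in\fm}|g_1(\alp)g_2(\alp)|^{1/40}=o(P^{js-3}).\qedhere \]
\end{proof}

Now let $s\ge8$. The case $j=1$ of Lemma \ref{DH} gives $\widehat D_\pm(\tau)=o(P^{s-3})$, uniformly in $\tau$. Since $\delta$ is arbitrary and $\fJ$ is bounded, \eqref{sandwich} implies that
\begin{equation}\label{uniform}
R(\tau)=2\eta P^{s-3}\fJ(\tau/P^3)+o(P^{s-3}),
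\end{equation}
uniformly for $\tau\in\bR$.

To deduce Theorem \ref{Waring}, translate the variables so that $0\le\mu_i<1$ for all $i$. The condition $x_i>\mu_i$ then reads $x_i\ge1$. The polynomials $h_i(x)=(x-\mu_i)^3$ are monic, and they satisfy the irrationality condition because $3\mu_1\notin\bQ$. For large $\tau$ and $P=\lceil2\tau^{1/3}\rceil$ we have $N(\tau)=R(\tau)$. The theorem now follows from \eqref{uniform} and \eqref{Jvalue}.

\section{A full density result}
\label{FD}

We turn to Theorem \ref{FullDensity}. Keep the notation of \S\ref{AF}, with $h_i(x)=(x-\mu_i)^3$ and $0\le\mu_i<1$. For large $X$ put $P=\lceil2X^{1/3}\rceil$, so that $N(\tau)=R(\tau)$ for $0\le\tau\le X$.

If $s\ge4$ then Plancherel's theorem and the case $j=2$ of Lemma \ref{DH} give
\[ \int_\bR|\widehat D_\pm(\tau)|^2\d\tau=o(P^{2s-3}). \]
Squaring and integrating \eqref{sandwich}, we obtain
\[ \limsup_{P\to\infty}P^{3-2s}\int_\bR|R(\tau)-2\eta P^{s-3}\fJ(\tau/P^3)|^2\d\tau\le3\delta^2\int_\bR\fJ(t)^2\d t. \]
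The left hand side is independent of $\delta$, so it vanishes. In view of \eqref{Jvalue}, this proves \eqref{variance}. For fixed $c\in(0,1)$, the integrand in \eqref{variance} is $\gg_cX^{2s/3-2}$ on $Z(X)\cap[cX,X]$. This set therefore has measure $o(X)$. As $c$ is arbitrary, we have $\meas(Z(X))=o(X)$.

Now let $s=7$, and take $\delta=\eta/2$. Let $\fn$ be the set of $\alp\in\fm\cup\ft$ for which $|g_i(\alp)|\le P^{0.752}$ for all $i$. Let $D$ be the function equal to $G\widehat w_-$ on $\fn$ and to zero elsewhere. At each point of $(\fm\cup\ft)\setminus\fn$, the largest of the $|g_i|$ exceeds $P^{0.752}$. Bounding every factor by the largest one and applying Lemma \ref{ChowMajor}, we find that \eqref{unit} holds with $j=1$ when the integrals are restricted to this set. The proof of Lemma \ref{DH} then gives
\[ \int_\bR|D_-(\alp)-D(\alp)|\d\alp=o(P^4). \]
Consequently, for $X/2\le\tau\le X$,
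\[ N(\tau)\ge\eta P^4\fJ(\tau/P^3)-|\widehat D(\tau)|-o(P^4). \]
By \eqref{Jvalue}, it follows that $|\widehat D(\tau)|\gg P^4$ on $Z(X)\cap[X/2,X]$. On the other hand, H\"older's inequality, \eqref{kernel} and Theorem \ref{Hua} with $u=7.95$ give
\[ \int_\bR|D(\alp)|^2\d\alp\ll P^{0.752(14-u)+u-3}\le P^{19/2}. \]
By Plancherel's theorem, the set $Z(X)\cap[X/2,X]$ has measure $O(P^{3/2})=O(X^{1/2})$. A sum over dyadic ranges finishes the proof of Theorem \ref{FullDensity}.

\section{Sums of cubic polynomials}
\label{gen}

Finally we deduce Theorem \ref{general} from \eqref{uniform}. Suppose first that all the $a_i$ are positive, so that each $h_i$ is bounded below on $\bN$. Let $C$ be a large constant, and put $P=\lceil C\tau^{1/3}\rceil$. For large $\tau$, every solution $\bx\in\bN^s$ to \eqref{genineq} lies in $[1,P]^s$, and $\tau/P^3\le\min_ia_i$. The asymptotic formula thus follows from \eqref{uniform} and \eqref{Jvalue}.

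Now let the signs be arbitrary, and fix $\tau\in\bR$. Replacing some of the variables $x_i$ by $-x_i$ preserves the irrationality condition, so we may arrange that $a_1<0$ and $a_2,\ldots,a_s>0$. Let $\fJ_1$ be the density of $a_2z_2^3+\ldots+a_sz_s^3$. It is continuous and nonnegative, and by \eqref{Jvalue}, with $s-1$ variables, it is positive at all small positive arguments. Hence
\[ \fJ(0)=\int_0^1\fJ_1(|a_1|z^3)\d z>0. \]
By \eqref{uniform} and the continuity of $\fJ$, we have $R(\tau)\sim2\eta\fJ(0)P^{s-3}$ as $P\to\infty$. In particular \eqref{genineq} has infinitely many integral solutions.

\begin{thebibliography}{99}

\bibitem{Big2018}
K. Biggs, \emph{On the asymptotic formula in Waring's problem with shifts}, J. Number Theory \textbf{189} (2018), 353--379.

\bibitem{Cho2015}
S. Chow, \emph{Sums of cubes with shifts}, J. Lond. Math. Soc. (2) \textbf{91} (2015), 343--366. Results are numbered as in arXiv:1409.4258.

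\bibitem{Cho2016}
S. Chow, \emph{Waring's problem with shifts}, Mathematika \textbf{62} (2016), 13--46.

\bibitem{CD2026}
S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{Dav1939}
H. Davenport, \emph{On Waring's problem for cubes}, Acta Math. \textbf{71} (1939), 123--143.

\bibitem{DH1946}
H. Davenport and H. Heilbronn, \emph{On indefinite quadratic forms in five variables}, J. London Math. Soc. \textbf{21} (1946), 185--193.

\bibitem{DLLSZ}
Y. Ding, H. Li, Z. Liu, Y.-C. Sun and L. Zhao, \emph{Sums of eight cubes of primes}, arXiv:2612.20713.

\bibitem{Fre2002}
D. E. Freeman, \emph{Asymptotic lower bounds and formulas for Diophantine inequalities}, Number theory for the millennium II, A K Peters, Natick, MA, 2002, 57--74.

\bibitem{Fre2003}
D. E. Freeman, \emph{Additive inhomogeneous Diophantine inequalities}, Acta Arith. \textbf{107} (2003), 209--244.

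\bibitem{GK1991}
S. W. Graham and G. Kolesnik, \emph{Van der Corput's method of exponential sums}, London Math. Soc. Lecture Note Ser. \textbf{126}, Cambridge University Press, 1991.

\bibitem{HW2022}
K. Hughes and T. D. Wooley, \emph{Discrete restriction for $(x,x^3)$ and related topics}, Int. Math. Res. Not. (2022), no. 20, 15612--15631.

\bibitem{Lin1943}
Yu. V. Linnik, \emph{On the representation of large numbers as sums of seven cubes}, Mat. Sbornik \textbf{12} (1943), 218--224.

\bibitem{PW2014}
S. T. Parsell and T. D. Wooley, \emph{Exceptional sets for Diophantine inequalities}, Int. Math. Res. Not. (2014), no. 14, 3919--3974.

\bibitem{RS2006}
O. Robert and P. Sargos, \emph{Three-dimensional exponential sums with monomials}, J. Reine Angew. Math. \textbf{591} (2006), 1--20.

\bibitem{Vau1986}
R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.

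\bibitem{Vau1989}
R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.

\bibitem{Vau1997}
R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, 1997.

\bibitem{Woo2012}
T. D. Wooley, \emph{The asymptotic formula in Waring's problem}, Int. Math. Res. Not. (2012), no. 7, 1485--1504.

\end{thebibliography}

\end{document}
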